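\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\err}{\mathrm{err}}
\newcommand{\ent}{\mathrm{ent}}
\newcommand{\Weak}{\mathrm{Weak}}

\begin{document}

\title{One Step of Replica Symmetry Breaking for\\ Diluted Spin-Glasses and Random $k$-SAT}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the free energy of two diluted spin-glasses in their glassy phase: random $k$-SAT, and the $\pm J$ $k$-spin model with even $k$, also known as random $k$-XORSAT. Let the clause density be any fixed multiple, larger than one, of the large-$k$ satisfiability threshold. For every sufficiently large $k$, and every temperature from a given one down to zero, we prove that the free energy is given by the {\em one-step replica symmetry breaking} formula, evaluated at the fixed point of survey propagation. In particular, we obtain the exact limiting optimum of random MAX-$k$-SAT and MAX-$k$-XORSAT at these densities, confirming the prediction of the cavity method.

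The proof applies the cavity method to a tilted measure on clusters of configurations. Its main steps are two contraction estimates for the influences along a random tree, one within a cluster and one across clusters. Both are uniform in the temperature.
\end{abstract}

\maketitle

\section{Introduction}

The high-temperature phase of spin-glasses on sparse random graphs is by now well charted. Efthymiou and Zampetakis \cite{EZ} found the reconstruction threshold for broadcasting with random symmetric $2\times2$ matrices. Together with \cite{GT,CEJKK}, their result shows that for the Edwards--Anderson model on $G(n,d/n)$ reconstruction begins exactly where replica symmetry breaks. Here we ask what happens beyond the breaking point.

For interactions among $k\geq 3$ spins, physicists have a precise answer \cite{MP,FLRZ,MZ}. Over a wide range of parameters the Gibbs distribution should split into clusters that do not split any further. The free energy, and the optimum of the associated combinatorial problem, should then be computable from a single tree recursion called {\em survey propagation}. This scenario is called {\em one-step replica symmetry breaking} (1RSB).

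We study the two standard examples. A random formula $G$ has $n$ variables and $\mathrm{Poisson}(\alpha n)$ independent clauses. A clause $a$ has $k$ independent uniform variables $v_1,\dots,v_k$ and $k$ independent uniform signs $\epsilon_1,\dots,\epsilon_k$. For $\sigma\in\{\pm1\}^n$, the indicator that $a$ is violated is
\[
V_a(\sigma)={\bf 1}\{\epsilon_i\sigma_{v_i}=-1\text{ for all }i\}\quad\text{(SAT)},
\qquad
V_a(\sigma)={\bf 1}\Big\{\prod_i\epsilon_i\sigma_{v_i}=-1\Big\}\quad\text{(XOR)}.
\]
The second model is the $k$-spin version of the Edwards--Anderson model with $\pm1$ couplings, and for it we always take $k$ even. The energy and the partition function are
\[
E(\sigma)=\sum_aV_a(\sigma),\qquad Z_\beta=\sum_\sigma e^{-\beta E(\sigma)}.
\]
We write $d=k\alpha$ for the expected degree, and $p$ for the probability that a random clause is violated by a fixed $\sigma$. Thus $p=2^{-k}$ for SAT and $p=1/2$ for XOR.

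The 1RSB prediction has been verified for several problems with hard constraints. Ding, Sly and Sun obtained the $k$-SAT threshold for large $k$ \cite{DSS}, and the independence ratio of random regular graphs of large degree \cite{DSSind}. The number and the geometry of the solutions of random regular NAE-SAT were determined in \cite{SSZ,NSS}. These works apply the second moment method to combinatorial encodings of clusters.

Less is known above the satisfiability threshold and at positive temperature. Interpolation shows that the 1RSB formula is a one-sided bound \cite{FL,PT}. For MAX-$k$-SAT, Achlioptas, Naor and Peres \cite{ANP} gave bounds that agree to leading order as $k\to\infty$. Very recently, the M\'ezard--Parisi formula for diluted models was proved \cite{OAI,Pan}. It expresses the free energy as an infimum over hierarchies of {\em unbounded} depth, and does not say whether a finite depth suffices. This depends on the parameters. The 1RSB solution is predicted to be unstable at high density \cite{MPR}, and for regular MAX-NAE-SAT it provably fails at densities of order $4^k/k^3$ \cite{BSZ}.

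We prove that depth one suffices when $k$ is large and the density is a fixed multiple of the satisfiability threshold, and we identify the optimiser. To our knowledge, no exact 1RSB formula was previously known for either model in this regime. The proof does not use \cite{OAI,Pan}.

\subsection{Surveys and the one-step formula}

Fix $0<y\leq\beta$. A spin has {\em field} $h\in[-\infty,\infty]$ if it equals $+1$ with probability $1/(1+e^{-\beta h})$. If the spins of a clause have joint law $\omega$, the {\em cost} of the clause is
\[
w=-\beta^{-1}\log\omega\big(e^{-\beta V}\big)\in[0,1].
\]
When only the fields are specified, the spins are taken to be independent.

A {\em star} consists of a variable $o$ and $\mathrm{Poisson}(d)$ clauses containing $o$. Each clause has random signs and $k-1$ further variables of its own, called leaves. Given fields on the leaves, let $w_a(s)$ be the cost of $a$ when $o$ has spin $s$, and put
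\begin{equation}\label{eq:star}
X_s=\sum_aw_a(s),\qquad h_o=X_--X_+,\qquad z=\big(e^{-\beta X_+}+e^{-\beta X_-}\big)^{y/\beta}.
\end{equation}
As $\beta\to\infty$ these quantities converge, uniformly in the fields, and this defines them for $\beta=\infty$.

A {\em survey} is a probability measure on $[-\infty,\infty]$. It represents the distribution, over the clusters, of the field at one variable. Let $\Pi$ be the law of a random survey. Place independent surveys with law $\Pi$ on the leaves of a star, and let $\av{\cdot}$ denote the average over fields drawn independently from these surveys. The survey $P_o$ at the centre is defined by
\begin{equation}\label{eq:SP}
P_o(f)=\av{z\,f(h_o)}/\av{z}.
\end{equation}
We write $\cT\Pi$ for the law of $P_o$. The {\em 1RSB functional} is
\begin{equation}\label{eq:B}
\cB(y,\Pi)=\E\log\av{z}-\alpha(k-1)\,\E\log\av{e^{-yw}},
\end{equation}
where $w$ is the cost of a single random clause that carries $k$ independent surveys with law $\Pi$.

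We use the following known facts.

\begin{theorem}[\cite{BGT,Gam,FL,PT}]\label{thm:known}
For both models and all $\alpha,\beta\in(0,\infty)$, the limit
\[
F(\beta)=\lim_{n\to\infty}\frac1{\beta n}\E\log Z_\beta
\]
exists, and $F(\beta)\leq\cB(y,\Pi)/y$ for all $0<y\leq\beta$ and all $\Pi$.
\end{theorem}

The bound is stated in \cite{PT} for even $k$. For SAT the same proof covers odd $k$, see \cite{DSS}. We put $F(\infty)=\lim_{\beta\to\infty}F(\beta)$. Since $|\beta^{-1}\log Z_\beta+\min E|\leq n\beta^{-1}\log2$, Azuma's inequality gives $n^{-1}\min E\to-F(\infty)$ in probability.

\section{Results}

We parametrise the density as $\alpha=\lambda/p$. As $k\to\infty$, the satisfiability threshold corresponds to $\lambda_{\rm s}=\log2$ for SAT and $\lambda_{\rm s}=1/2$ for XOR. Let
\[
M(y)=1-p+pe^{-y},\qquad \Phi(y)=\log2+\alpha\log M(y).
\]
For $\lambda>\lambda_{\rm s}$ the function $\Phi(y)/y$ has a unique minimiser $y_c$, which stays bounded as $k\to\infty$. Given $\beta_0>0$ and $\beta\geq\beta_0$, set
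\[
y_0=\min\{\beta_0/2,\ (40\lambda)^{-1/2}\},\qquad y_1=\min\{\beta,\ y_c+1\}.
\]
Finally, let $P_*=\frac12(\delta_{+\infty}+\delta_{-\infty})$, and let $\Pi_*$ be the point mass at $P_*$.

\begin{theorem}\label{thm:main}
For either model, any $\lambda>\lambda_{\rm s}$ and any $\beta_0>0$, there is $k_0$ such that the following holds for all $k\geq k_0$ and all $\beta\in[\beta_0,\infty]$.

For every $y\in[y_0,y_1]$, the iterates $\cT^j\Pi_*$ converge to a fixed point $\Pi_y$ of $\cT$, and
\[
F(\beta)=\min_{y_0\leq y\leq y_1}\frac{\cB(y,\Pi_y)}{y}.
\]
Moreover, every minimiser differs from $\min\{\beta,y_c\}$ by an amount that tends to zero as $k\to\infty$.
\end{theorem}

The formula is exact for each fixed $k\geq k_0$. The Parisi parameter is $y/\beta$, so by the last assertion it is smaller than one once $\beta$ is slightly above $y_c$. The proof of Theorem \ref{thm:main} is in Section \ref{sec:main}.

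\subsection{Random MAX-$k$-SAT and MAX-$k$-XORSAT}

At $\beta=\infty$ all the costs produced by the iteration lie in $\{0,1\}$, and each survey enters the recursion through one number $\zeta\in[0,1]$. Explicitly, given a law for $\zeta$, take $\mathrm{Poisson}(d)$ clauses and give each of them $k-1$ independent copies of $\zeta$. Under $\av{\cdot}$, each clause independently sends a {\em warning} with probability $\zeta_1\cdots\zeta_{k-1}$. A warning is against one of the two spins. Let $X_s$ count the warnings against $s$, and put $z=e^{-y\min\{X_+,X_-\}}$.

\begin{itemize}
\item For SAT, each clause is assigned in advance a uniform spin to warn against. The recursion is $\zeta'=\av{z{\bf 1}\{X_+>X_-\}}/\av z$, and it starts from $\zeta=1/2$. Put $\kappa=1$.
\item For XOR, each warning picks a uniform spin under $\av{\cdot}$. The recursion is $\zeta'=\av{z{\bf 1}\{X_+\neq X_-\}}/\av z$, and it starts from $\zeta=1$. Put $\kappa=1/2$.
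\end{itemize}

\begin{corollary}\label{cor:max}
For $\lambda>\lambda_{\rm s}$ and $k\geq k_0(\lambda)$, the recursion converges in law for each $y\in[y_0,y_c+1]$, and
\[
\frac1n\min_\sigma E(\sigma)\ \longrightarrow\
-\min_{y_0\leq y\leq y_c+1}\frac1y\Big[\E\log\av z-\alpha(k-1)\,\E\log\big(1-\kappa(1-e^{-y})\zeta_1\cdots\zeta_k\big)\Big]
\]
in probability, where the right-hand side is evaluated at the limit law.
\end{corollary}

For SAT, this is the formula predicted by M\'ezard and Zecchina \cite{MZ}.

Our $k_0$ depends on $\lambda$, so we do not cover densities whose ratio to the threshold tends to one with $k$. The results concern the free energy, and we make no claim about the limiting law of the cluster weights.

\subsubsection*{Notation}
The letters $C,c$ denote positive constants that depend only on $\lambda$ and $\beta_0$. In particular, they do not depend on $k$, $\beta$ or $y\in[y_0,y_1]$. We always assume that $k$ is sufficiently large. Terms $o(1)$, and the abbreviation w.h.p., refer to $n\to\infty$ with everything else fixed. We write $\ent$ for the binary entropy, $\|\cdot\|_2$ for the $L^2$ norm of a random variable, and $B(\sigma,\ell)$ for the Hamming ball of radius $\ell$. Also, $Z_t(S)=\sum_{\tau\in S}e^{-tE(\tau)}$. We fix
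\[
r=k^{-25},\qquad \eta=3\,\ent(r),\qquad H=c_0k,
\]
where the small constant $c_0$ is determined in Section \ref{sec:contraction} and Appendix \ref{app}.

\section{Approach}

By Theorem \ref{thm:known} we only need a lower bound on $F$. Following Monasson \cite{Mon}, we would like to sum, over the clusters, the weight of each cluster raised to the power $y/\beta$. For small $y$ no single cluster dominates this sum, and the sum can be computed by adding one variable at a time, as in Aizenman, Sims and Starr \cite{ASS}. We then increase $y$ for as long as no cluster dominates.

It is awkward to define the clusters of an arbitrary formula. We use Hamming balls instead, as in the potential of Franz and Parisi \cite{FP}. With $B_\sigma=B(\sigma,rn)$, let
\begin{equation}\label{eq:cluster}
W(\sigma)=\frac{e^{-yE(\sigma)}}{Z_y(B_\sigma)}\,Z_\beta(B_\sigma)^{y/\beta},\qquad
\cZ=\sum_\sigma W(\sigma),\qquad \nu(\sigma)=\frac{W(\sigma)}{\cZ}.
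\end{equation}
Summed over a well-separated cluster, the first factor of $W$ gives one. Adding a clause changes $W$ by a factor in $[e^{-2y},e^y]$, however large $\beta$ is. This is what allows us to reach zero temperature.

As in Talagrand's analysis of the dense $p$-spin model for large $p$ \cite{Tal00}, crude moment estimates give an approximate picture, and cavity arguments make it exact. There are two such arguments. They correspond to the two instabilities of the 1RSB solution described in \cite{MPR}.

\subsection*{Within a cluster}
We show that random variables are asymptotically independent inside $B_\sigma$. As in \cite{EZ}, we bound correlations by the influences in the recursion for log-ratios. Worst-case influences are far too large here. However, a variable with a strong field transmits almost no influence, and we prove that nearly all variables keep a strong field under {\em every} assignment to a bounded set of pinned variables. The recursion therefore contracts the range of the field over these assignments. Working with ranges avoids all changes of measure of order $e^\beta$.

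\subsection*{Across clusters}
We then show that the fields at random variables are asymptotically independent under $\nu$. The moment estimates imply that most surveys are close to $P_*$, and in this region \eqref{eq:SP} contracts in $L^2$. For SAT the contraction is of Kesten--Stigum type: the random signs make the contributions of the clauses add in squares. Such cancellations were used at high temperature in \cite{Tal01}, and the convergence of survey propagation at $y=\infty$ was proved in \cite{DSS}.

\section{Survey recursions and Influences}

For an interval $I\subseteq[-\infty,\infty]$, let $|I|_y=\int_Ie^{-y|h|}\,dh$. This defines a metric of diameter at most $C$ on the fields. We write $\|P-P'\|$ for the corresponding Wasserstein-1 distance between surveys. Put
\[
\xi(h)=\min\{1,e^{-yh}\},\quad \xi_0=1/2\quad\text{(SAT)},\qquad\qquad \xi(h)=\xi_0=1\quad\text{(XOR)}.
\]
In both models, $d\,\xi_0^k\leq2\lambda k$.

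\begin{lemma}\label{lem:influence}
Consider a clause, possibly with one spin fixed, and two laws $\omega,\omega'$ for its free spins. Suppose that under both laws the field of spin $i$, given any values of the earlier spins, lies in an interval $I_i$. Then the two costs satisfy
\[
|w-w'|\leq C\sum_i|I_i|_y\prod_{l\neq i}\max_{h\in I_l}\xi(\epsilon_lh).
\]
\end{lemma}

\begin{proof}
Treat each conditional field $h=h_i(\tau_{<i})$ as a free parameter. With $\tilde\omega\propto\omega\,e^{-\beta V}$,
\[
\frac{\partial w}{\partial h}=-\tilde\omega(\tau_{<i})\big[\tilde\omega(\tau_i=1\mid\tau_{<i})-\omega(\tau_i=1\mid\tau_{<i})\big].
\]
The fields of the two conditional laws differ by at most $1$. So the bracket is at most $\min\{1,e^{-\beta(|h|-1)}\}\leq e^ye^{-y|h|}$ in absolute value. Move all the fields of spin $i$ simultaneously, at constant speed in our metric. As the weights $\tilde\omega(\tau_{<i})$ sum to one, $w$ changes by at most $e^y|I_i|_y$. This proves the lemma for XOR.

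For SAT, the cost is zero if the fixed literal is true. Otherwise
\[
w=-\beta^{-1}\log\Big(1-(1-e^{-\beta})\prod_l\pi_l\Big),\qquad \pi_l=\frac1{1+e^{\beta\epsilon_lh_l}}\leq\xi(\epsilon_lh_l),
\]
where $h_l\in I_l$ is the field given that all earlier literals are false. If $\epsilon_lh_l\leq0$ for all $l\neq i$, then $\prod_{l\neq i}\xi(\epsilon_lh_l)=1$ and we use the previous bound on $\partial w/\partial h_i$. If not, then $\prod_l\pi_l\leq1/2$, and $|\partial w/\partial h_i|\leq2\pi_i(1-\pi_i)\prod_{l\neq i}\pi_l$. Since $\pi_i(1-\pi_i)\leq e^{-y|h_i|}$, the claim follows.
\end{proof}

\begin{definition}
For a survey $P$, let $\err(P)=\sum_{s=\pm1}\big(\frac12-P(sh\geq H)\big)_+$. A random survey $P$, or its law, is {\em regular} if $\|\err(P)\|_2\leq k^{-5}$.
\end{definition}

A field $h$ drawn from $P$ can be coupled with a uniform sign $s$ so that $sh\geq H$, except with probability $\err(P)$. Hence
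\begin{equation}\label{eq:near}
\|P-P_*\|\leq C\,\err(P)+e^{-ck}.
\end{equation}
Since $\err$ is lower semicontinuous, the regular laws form a compact set.

\begin{proposition}\label{prop:contraction}
Let $y\in[y_0,y_1]$.
\begin{enumerate}
\item[(a)] Let $\beta<\infty$, and let $P,P',P''$ be jointly distributed regular surveys. Place independent copies of the triple on the leaves of a star. If $\Omega=1$ or $\Omega=\av z\av z'/(\av z'')^2$, then
\[
\E\big[\Omega\,\|P_o-P_o'\|^2\big]\leq\tfrac14\,\E\|P-P'\|^2.
\]
\item[(b)] For $\beta\leq\infty$, the map $\cT$ has a unique regular fixed point $\Pi_y=\lim_j\cT^j\Pi_*$. The quantity $\cB(y):=\cB(y,\Pi_y)$ is jointly continuous in $(\beta,y)$, and $|\cB(y)-\Phi(y)|\leq e^{-ck}$.
\end{enumerate}
\end{proposition}

We prove Proposition \ref{prop:contraction} in Section \ref{sec:contraction}.

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

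Let $\beta<\infty$ and $\phi_n(y)=n^{-1}\E\log\cZ$. Since $y\leq\beta$, we have $Z_y(B_\sigma)/|B_\sigma|\leq Z_\beta(B_\sigma)^{y/\beta}\leq Z_y(B_\sigma)$. Therefore
\begin{equation}\label{eq:sandwich}
W(\sigma)\leq e^{-yE(\sigma)},\qquad e^{-n\,\ent(r)}Z_y\leq\cZ\leq Z_y.
\end{equation}
At $y=\beta$ we have $\cZ=Z_\beta$. Differentiating $\log W$ shows that $\phi_n$ is Lipschitz in $y$, uniformly in $n$.

The first ingredient is a starting point for $y$. It is proved in Appendix \ref{app}.

\begin{lemma}\label{lem:start}
We have $\liminf_n\phi_n(y_0)\geq\Phi(y_0)-2\,\ent(r)$.
\end{lemma}

Put
\[
\Theta(y)=\max\{\Phi(y)-\eta,\ yF(\beta)\}.
\]
A sequence of integers $n\to\infty$ is {\em admissible} for $y$ if $\liminf\phi_n(y)>\Theta(y)$ along it. The second ingredient is proved in Section \ref{sec:increment}.

\begin{theorem}\label{thm:increment}
For $y\in[y_0,y_1]$, along every admissible sequence we have
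\[
\liminf\big[(n+1)\phi_{n+1}(y)-n\phi_n(y)\big]\geq\cB(y).
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We have $(\Phi/y)'=(y\Phi'-\Phi)/y^2$. The numerator equals $-\log2$ at zero and has derivative $y\Phi''$, where $c\leq\Phi''\leq\lambda$ on $[0,y_c+1]$. Hence
\begin{equation}\label{eq:shape}
\frac{\Phi(y_0)}{y_0}\geq\frac{\Phi(2y_0)}{2y_0}+c,\qquad
\frac{\Phi(y_c+1)}{y_c+1}\geq\frac{\Phi(y_c)}{y_c}+c.
\end{equation}
The same computation and Proposition \ref{prop:contraction}(b) give the claim about the minimisers. By the continuity in that proposition, it suffices to prove the formula for $\beta<\infty$.

Theorem \ref{thm:known} gives $F(\beta)\leq\min_y\cB(y)/y$. Suppose that the inequality is strict. Since $\cB\geq\Phi-e^{-ck}>\Phi-\eta$, the continuous function $\cB-\Theta$ is then bounded away from zero on $[y_0,y_1]$. We claim that
\begin{equation}\label{eq:boot}
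\liminf_n\phi_n(y)\geq\cB(y)\qquad\text{for all }y\in[y_0,y_1].
\end{equation}
Summing the increments in Theorem \ref{thm:increment} shows that \eqref{eq:boot} holds at any $y$ with $\liminf_n\phi_n(y)>\Theta(y)$.

The function $t^{-1}\log Z_t$ is decreasing in $t$. Jensen's inequality, given the number of clauses, shows that $n^{-1}\E\log Z_t\leq\Phi(t)$. Thus $F(\beta)\leq\Phi(2y_0)/(2y_0)$. By Lemma \ref{lem:start} and \eqref{eq:shape}, we obtain \eqref{eq:boot} at $y_0$. If \eqref{eq:boot} holds at $y$, the Lipschitz bound gives $\liminf_n\phi_n>\Theta$ on a neighbourhood of $y$ whose size does not depend on $y$. So \eqref{eq:boot} extends to the whole interval.

If $y_1=\beta$, then \eqref{eq:boot} says that $F(\beta)\geq\cB(\beta)/\beta$, a contradiction. If $y_1=y_c+1$, then \eqref{eq:sandwich} gives $\phi_n(y_1)/y_1\leq\Phi(y_c)/y_c$. This contradicts \eqref{eq:shape}, \eqref{eq:boot} and $\cB\geq\Phi-e^{-ck}$.
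\end{proof}

\section{Proof of Theorem \ref{thm:increment}}\label{sec:increment}

Enlarging the radius of a ball by one multiplies its $Z_t$-weight by at most $(n+1)e^{t\Delta}$, where $\Delta$ is the maximum degree. It follows that $\phi_{n+1}-\phi_n\to0$. So every shift of an admissible sequence by a constant is admissible. From here to the end of Section \ref{sec:independence}, we work along such sequences.

\subsection*{The approximate picture}
Given $\sigma$ and a set $S$ of variables, let $\Weak(S)$ be the set of variables $v$ for which some $\tau$, equal to $\sigma$ outside $S$, satisfies
\[
E(\tau^{v\leftarrow-\sigma_v})-E(\tau^{v\leftarrow\sigma_v})<2H.
\]
Here $\tau^{v\leftarrow s}$ is $\tau$ with the spin at $v$ set to $s$. Note that $\Weak(S)$ is increasing in $S$. Call $\sigma$ {\em good} if $|\Weak(S)|\leq rn/100$ whenever $|S|\leq10rn$, and {\em bad} otherwise. Call a pair $(\sigma,\tau)$ at distance $\delta n$ {\em intermediate} if $r/2\leq\min\{\delta,1-\delta\}\leq1/2-k^{-11}$. The next lemma is proved in Appendix \ref{app}.

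\begin{lemma}\label{lem:moments}
With probability $1-O(n^{-3})$,
\[
\sum_{\sigma\ \mathrm{bad}}e^{-yE(\sigma)}\leq e^{n(\Phi(y)-3\eta)},\qquad
\sum_{(\sigma,\tau)\ \mathrm{intermediate}}e^{-yE(\sigma)-yE(\tau)}\leq e^{n(2\Phi(y)-3\eta)}.
\]
This remains true if the expected number of clauses is $\alpha n+O(1)$.
\end{lemma}

By Azuma's inequality, $n^{-1}\log\cZ$ and $n^{-1}\log Z_\beta$ are exponentially concentrated. Admissibility then shows that $\cZ\geq e^{n(\Phi(y)-\eta)}$, and that $Z_\beta^{y/\beta}/\cZ$ is exponentially small. A ball $B$ of radius $rn/2$ is contained in $B_\tau$ for every $\tau\in B$, so $\nu(B)\leq Z_\beta^{y/\beta}/\cZ$. We apply this to the balls around $\sigma$ and $-\sigma$, and use Lemma \ref{lem:moments} and \eqref{eq:sandwich}. With probability $1-O(n^{-3})$,
\begin{equation}\label{eq:apriori}
\frac1\cZ\sum_{\sigma\ \mathrm{bad}}e^{-yE(\sigma)}
\quad\text{and}\quad
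\nu^{\otimes2}\big(|\sigma\cdot\tau|>2k^{-11}n\big)
\quad\text{are exponentially small in }n.
\end{equation}

Let $\mu_{t,\sigma}$ be the Gibbs distribution at inverse temperature $t$, restricted to $B_\sigma$. For a set $U$ of variables, let $I_u(U)$ be the smallest interval that contains the field of $u$ under $\mu_{\beta,\sigma}$, conditional on each assignment to $U\setminus\{u\}$. This interval is increasing in $U$. We denote the unconditional field by $h_u=h_u(\sigma)$.

\begin{lemma}\label{lem:rigid}
The following hold uniformly over formulas, good $\sigma$, and sets $U$ of bounded size.
\begin{enumerate}
\item[(a)] Let $t\in\{y,\beta\}$. The Gibbs distribution at inverse temperature $t$, restricted to $B_\sigma$ or to $B(\sigma,2rn)$ and conditioned on any assignment to $U$, gives mass $1-o(1)$ to $B(\sigma,rn/10)$.
\item[(b)] For large $n$, all but at most $rn/10$ variables $u$ satisfy $\sigma_uI_u(U)\subseteq[H,\infty]$.
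\end{enumerate}
\end{lemma}

\subsection*{The exact picture}
Lemma \ref{lem:rigid} is proved in Section \ref{sec:rigid}. In Section \ref{sec:purity} we deduce from it that the clusters do not split.

\begin{proposition}\label{prop:purity}
Let $\sigma\sim\nu$. The marginal of $\mu_{\beta,\sigma}$ on any fixed number of uniformly random variables is w.h.p.\ within total variation $o(1)$ of a product measure.
\end{proposition}

This gives cavity equations for $\nu$. Let $G^+$ be obtained from $G$ by attaching a star with a new centre $o$ and uniformly random leaves. The superscript $+$ refers to $G^+$. Define $z$ and $h_o$ by \eqref{eq:star}, with the fields $h_u(\sigma)$ at the leaves.

\begin{lemma}\label{lem:cavity}
Let $U$ consist of a fixed number of uniformly random variables, and let $f$ be continuous. Then, w.h.p.,
\[
\cZ^+/\cZ=\nu(z)+o(1),\qquad
\nu^+\big(f(h_o^+,h_U^+)\big)=\nu\big(z\,f(h_o,h_U)\big)/\nu(z)+o(1).
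\]
Similarly, adding a fixed number of random clauses $a$ to $G$ multiplies $\cZ$ by $\nu(\prod_ae^{-yw_a})+o(1)$.
\end{lemma}

\begin{proof}
Let $J(\sigma,\tau)=\nu(\sigma)\mu_{y,\sigma}(\tau)$. Under $J$, w.h.p.\ $\sigma$ is good and $\tau\in B(\sigma,rn/10)$. Then $B(\sigma,rn/10)\subseteq B_\tau\subseteq B(\sigma,2rn)$. By Lemma \ref{lem:rigid}(a), for $t\in\{y,\beta\}$ we have $Z_t(B_\tau)=(1+o(1))Z_t(B_\sigma)$, and $\mu_{t,\tau}$ is within $o(1)$ of $\mu_{t,\sigma}$ in total variation. In particular $J(\tau,\sigma)=(1+o(1))J(\sigma,\tau)$, so $J$ is within $o(1)$ of its transpose. Exchanging $\sigma$ and $\tau$ gives
\begin{equation}\label{eq:resample}
\nu\big(g_1(\sigma)g_2(\sigma)\big)=\nu\big(\mu_{y,\sigma}(g_1)\,g_2(\sigma)\big)+o(1)
\end{equation}
for bounded $g_1,g_2$, provided that $g_2$ is a uniformly continuous function of $(\mu_{y,\sigma},\mu_{\beta,\sigma})$.

Let $E_o(\tau,s)$ be the energy of the star, and let $\psi_t(\tau)=\sum_se^{-tE_o(\tau,s)}$. Bad configurations contribute $o(\cZ)$ to $\cZ^+$, by \eqref{eq:sandwich} and \eqref{eq:apriori}. For good $\sigma$, Lemma \ref{lem:rigid}(a) allows us to replace the ball around $(\sigma,s)$ by $B_\sigma\times\{\pm1\}$. Thus
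\[
\sum_sW^+(\sigma,s)=(1+o(1))\,W(\sigma)\,\frac{\psi_y(\sigma)}{\mu_{y,\sigma}(\psi_y)}\,\mu_{\beta,\sigma}(\psi_\beta)^{y/\beta}.
\]
Likewise, for either $s$, the measure $\mu^+_{\beta,(\sigma,s)}$ is within $o(1)$ of the one proportional to $\mu_{\beta,\sigma}e^{-\beta E_o}$. By \eqref{eq:resample} we may drop the fraction when we average over $\sigma$. By Proposition \ref{prop:purity}, the last factor is $z+o(1)$, and the new fields are within $o(1)$ of $(h_o,h_U)$ in our metric. The argument for added clauses is the same.
\end{proof}

Let $P_u$ be the law of $h_u(\sigma)$ under $\nu$. The next result is proved in Section \ref{sec:independence}.

\begin{proposition}\label{prop:independence}
For any fixed number of uniformly random variables $u_1,\dots,u_j$, the joint law of their fields under $\nu$ is w.h.p.\ within $o(1)$ of $P_{u_1}\otimes\dots\otimes P_{u_j}$ in the weak topology. The empirical law of $(P_u)_u$ converges in probability to $\Pi_y$.
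\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:increment}]
In the formula on $n+1$ variables, let $G$ consist of the clauses that avoid the last variable. Their number is Poisson with mean $\alpha n-\alpha(k-1)+O(1/n)$. So $G$ is within total variation $o(1)$ of the formula on $n$ variables, and it satisfies \eqref{eq:apriori}. The formula on $n+1$ variables is w.h.p.\ $G^+$. The formula on $n$ variables is $G$ together with $\mathrm{Poisson}(\alpha(k-1)+O(1/n))$ further clauses.

By Lemma \ref{lem:cavity} and Proposition \ref{prop:independence}, the two resulting changes of $\log\cZ$ converge in law to $\log\av z$ and to $\sum_a\log\av{e^{-yw_a}}$, with surveys drawn from $\Pi_y$. The second change is at most $2y$ per clause in absolute value, so its expectation converges.

For the first change, Lemma \ref{lem:rigid}(a) gives $W^+(\sigma,s)\geq\frac13e^{-2y\deg(o)}W(\sigma)$ for good $\sigma$. So on the event \eqref{eq:apriori} this change is at least $-C(1+\deg(o))$. Off that event it is at most linear in the size of the formula, and contributes $o(1)$ in expectation. Fatou's lemma and \eqref{eq:B} complete the proof.
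\end{proof}

\section{Proof of Lemma \ref{lem:rigid}}\label{sec:rigid}

We first remove a small exceptional set, in the spirit of the cores used to study frozen variables \cite{AC}. Let $Q$ maximise $|\Weak(Q)\cap Q|-|Q|/5$ among the sets of size at most $10rn$. Comparison with the empty set gives $|Q|\leq rn/20$. Let $K$ be disjoint from $Q$, with $|K|\leq6rn$, and put $K'=\Weak(Q\cup K)\setminus Q$. Comparing $Q$ with $Q\cup K\cup K'$ gives $|K'|\leq(|K|+|K'|)/5$, that is,
\begin{equation}\label{eq:pruned}
|\Weak(Q\cup K)\setminus Q|\leq|K|/4.
\end{equation}

Fix $t$ and the ball, and let $\delta=e^{-2tH}\leq e^{-ck}$. For each of the $2^{|U|}$ assignments to $U$, run a stationary heat-bath chain for the corresponding conditional measure, sweeping through the variables in a fixed order. All the chains use the same uniform random numbers. A variable $v$ is set to $-\sigma_v$ when its number is below the conditional probability of $-\sigma_v$.

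If the chain currently differs from $\sigma$ on $S$, and $v\notin\Weak(S)$, then this probability is at most $\delta$. The restriction to the ball can only lower it. Let $A_j$ be the set of variables whose number in sweep $j$ is below $\delta$. W.h.p., $|A_j|+|U|\leq\frac32\delta n$ in each of any fixed number of sweeps.

Consider any family of the chains. Let $K_j$ be the set of variables outside $Q$ at which some chain of the family differs from $\sigma$ after sweep $j$. Then
\[
K_{j+1}\subseteq U\cup A_{j+1}\cup\big(\Weak(Q\cup K_j\cup K_{j+1})\setminus Q\big).
\]
If $|K_j|,|K_{j+1}|\leq3rn$, then \eqref{eq:pruned} yields $|K_{j+1}|\leq\frac13|K_j|+2\delta n$. So a family that satisfies $|K_j|\leq3rn$ from some sweep onwards satisfies $|K_j|\leq4\delta n$ after a bounded number of further sweeps.

A single chain always has at most $2rn$ disagreements, and $4\delta+2r\leq3r$. We can therefore add the chains to the family one at a time. After a bounded number of sweeps, the family of all chains w.h.p.\ has $|K_j|\leq4\delta n$.

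This proves (a), since $|Q|+4\delta n\leq rn/10$. For $t=\beta$ it also gives
\[
\sum_{u\notin Q}\ \max_{s\in\{\pm1\}^U}\mu_{\beta,\sigma}(\tau_u\neq\sigma_u\mid\tau_U=s)\leq\E|K_j|\leq5\delta n.
\]
At most $10\sqrt\delta\,n$ of the terms exceed $\sqrt\delta/2=e^{-\beta H}/2$. Every other $u\notin Q\cup U$ has $\sigma_uI_u(U)\subseteq[H,\infty]$. This proves (b). \qed

\section{Proof of Proposition \ref{prop:purity}}\label{sec:purity}

Let $N[v]$ consist of $v$ and the variables that share a clause with it. Let $U_L$ be the union of $N[v]$ over $L$ independent uniform variables $v$. Take $U=U_L$, with $L$ uniform on $\{1,\dots,L_0\}$. For $\sigma\sim\nu$ and a uniform variable $o$ of $G$, put
\[
D=\E\,|I_o(U)|_y.
\]
We show that $D\to0$ as $n\to\infty$ and then $L_0\to\infty$. By monotonicity in $U$, it follows that conditioning on any fixed number of random variables changes the marginal of $o$ by $o(1)$. This is the assertion of the proposition.

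We use the telescoping of Weitz \cite{Wei}. W.h.p.\ the clauses containing $o$ form a star that avoids $U$, and $\sigma$ is good. Fix an assignment to $U$. Let $\omega$ be the Gibbs distribution of the variables other than $o$, with this assignment and without the clauses at $o$, restricted to distance at most $rn$ from $\sigma$. It is within a factor $e^{\beta\deg(o)}$ of $\mu_{\beta,\sigma}$ conditioned on this assignment and on $\tau_o=\sigma_o$. By Lemma \ref{lem:rigid}(a), we may therefore ignore the effect of the spin at $o$ on the distance constraint.

Order the clauses at $o$, and let
\[
\omega_a\propto\omega\prod_{b<a}e^{-\beta V_b(\cdot,+1)}\prod_{b>a}e^{-\beta V_b(\cdot,-1)},
\]
where the second argument is the spin at $o$. The field at $o$ then equals
\[
\sum_a\big[w_a(-1)-w_a(+1)\big]+o(1),
\]
with the cost of $a$ computed under $\omega_a$.

Let a prime denote quantities of the formula $G-a$, with the same $\sigma$. Let $\partial a=\{u_1,\dots,u_{k-1}\}$ be the other variables of $a$, and put $U_a=U\cup N'[o]\cup\partial a$. The density of $\omega_a$ with respect to $\omega$ depends only on the spins in $N'[o]$. Hence, under $\omega_a$, the conditional fields of $u_i$ lie in $I'_{u_i}(U_a)$. Also, every point of $I_o(U)$ is within distance $1$ of $I_o'(U\cup\partial a)$. Lemma \ref{lem:influence} now gives
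\begin{equation}\label{eq:range}
|I_o(U)|_y\leq C\sum_{a\ni o}\Big(\max_{h\in I'_o(U\cup\partial a)}e^{-y|h|}\Big)
\sum_i|I'_{u_i}(U_a)|_y\prod_{l\neq i}\max_{h\in I'_{u_l}(U_a)}\xi(\epsilon_lh)+o(1).
\end{equation}

Take expectations and use $\nu\leq e^{3y}\nu'$. By the Mecke formula for Poisson processes, the sum over $a$ becomes $d$ times an expectation in which $G-a$ has the law of $G$. In this expectation the variables $o,u_1,\dots,u_{k-1}$ and the signs of $a$ are independent and uniform.

Each factor in \eqref{eq:range} is a bounded increasing function of its pinned set. Apart from the variable being examined, this set lies between $U_L$ and a copy of $U_{L+k}$ that is independent of that variable. Since $L$ is uniform, telescoping in $L$ shows that replacing the set by $U$ changes the factor by at most $Ck/L_0$ in expectation.

After these replacements, the factors are independent given $(G,\sigma,U)$. By Lemma \ref{lem:rigid}(b), the first factor has conditional mean at most $r/10+e^{-yH}\leq r$, and each factor of the last product has conditional mean at most $\xi_0+r$. Therefore
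\[
D\leq C\,d\,k\,r\,(\xi_0+r)^{k-2}D+O_k(1/L_0)+o(1).
\]
The coefficient of $D$ is at most $Ck^2r<1/2$, and the claim follows. \qed

\section{Proof of Proposition \ref{prop:independence}}\label{sec:independence}

We use the pinning lemma \cite{Mont,RT}. Let $X$ be a random vector with $n$ coordinates, each taking at most $m$ values. Reveal $L$ uniformly random coordinates, where $L$ is uniform on $\{1,\dots,L_0\}$. Then the conditional law of $j$ further random coordinates has expected relative entropy at most $j^2(\log m)/L_0$ with respect to the product of its marginals.

Partition $[-\infty,\infty]$ by a grid of mesh $\varepsilon$ in our metric, with a uniformly random offset. Let $U$ consist of $L$ uniform variables, and let $\gamma=\gamma(\sigma)$ record the cells that contain $(h_u)_{u\in U}$. Write $P_u^\gamma$ for the law of $h_u$ under $\nu(\cdot\mid\gamma)$. For independent $\gamma,\gamma'$ and a uniform variable $u$, put
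\[
D_n=\E\,\|P_u^\gamma-P_u^{\gamma'}\|^2.
\]
Call an error {\em negligible} if it vanishes as $n\to\infty$, then $L_0\to\infty$, and then $\varepsilon\to0$. By the pinning lemma, given $\gamma$, the fields at random variables are independent up to a negligible error in the weak topology.

Suppose that \eqref{eq:apriori} holds and that $\nu(\gamma)\geq1/n$. Together with Lemma \ref{lem:rigid}(b), this gives
\[
\frac1n\sum_u\nu(\sigma_u\mid\gamma)^2\leq2k^{-11}+o(1),\qquad
\frac1n\sum_u\nu(\sigma_uh_u<H\mid\gamma)\leq\frac r{10}+o(1),
\]
where $\nu(\sigma_u\mid\gamma)$ is the conditional mean of $\sigma_u$. We also have $\err(P_u^\gamma)\leq\frac12|\nu(\sigma_u\mid\gamma)|+\nu(\sigma_uh_u<H\mid\gamma)$. So $P_u^\gamma$, with $u$ uniform, is regular. The other values of $\gamma$ have total mass $o(1)$. The same argument shows that $P_u$ is regular.

By symmetry among the variables, we may compute $D_{n+1}$ at the centre of the star in $G^+$. Apply Lemma \ref{lem:cavity}. Because of the random offset, we may use the indicators of the cells as test functions. Let $\av\cdot^\gamma$ and $P_o^\gamma$ be computed from the surveys $P^\gamma_u$ at the leaves. Up to negligible errors, the value $\gamma$ has $\nu^+$-probability proportional to $\nu(\gamma)\av z^\gamma$, and the field at $o$ has conditional law $P_o^\gamma$.

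We apply Jensen's inequality to the normalising constant. For independent $\gamma,\gamma',\gamma''$ drawn under $\nu$, and up to negligible errors,
\[
D_{n+1}\leq\E\bigg[\frac{\av z^\gamma\av z^{\gamma'}}{(\av z^{\gamma''})^2}\,\|P_o^\gamma-P_o^{\gamma'}\|^2\bigg]\leq\frac14D_n.
\]
The second step is Proposition \ref{prop:contraction}(a), applied conditionally on $G$, the pinning and $\gamma,\gamma',\gamma''$. The exceptional events contribute $o(1)$, since the fraction is at most $4e^{2y\deg(o)}$.

This inequality holds along every shift of our sequence, with the same error bound. Taking the supremum of $\limsup D_n$ over all shifts, we find that $D_n$ is negligible. So we may replace $P_u^\gamma$ by $P_u$, and the first assertion follows.

Let $\Pi$ and $\Pi^+$ be the empirical laws of the surveys in $G$ and $G^+$. By the first assertion and Lemma \ref{lem:cavity}, the survey at $o$ is given by \eqref{eq:SP} up to $o(1)$, and the survey at a random old variable changes by $o(1)$. Thus $\Pi^+$ is w.h.p.\ within $o(1)$ of $\Pi$. For continuous $f$ and $g$, symmetry among the variables gives
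\[
\E\big[g(\Pi^+)\,\Pi^+(f)\big]=\E\big[g(\Pi^+)\,f(P_o^+)\big].
\]
Hence $\E[g(\Pi)\,(\Pi-\cT\Pi)(f)]\to0$. Choosing $g(\Pi)=(\Pi-\cT\Pi)(f)$ shows that every limit in law of $\Pi$ is almost surely a fixed point of $\cT$. It is also regular, so it equals $\Pi_y$ by Proposition \ref{prop:contraction}(b). \qed

\section{Proof of Proposition \ref{prop:contraction}}\label{sec:contraction}

Assume first that $\beta<\infty$, and let $D^2=\E\|P-P'\|^2$. For a clause $a$ of the star, put $w_a(0)=\frac12(w_a(+)+w_a(-))$. For $s\in\{+,-,0\}$, define
\[
A_a(s)=\av{e^{-yw_a(s)}},\quad A(s)=\prod_aA_a(s),\quad
\theta_a=\log\frac{A_a(+)}{A_a(-)},\quad
\rho_a=\frac{A_a(0)}{\sqrt{A_a(+)A_a(-)}}\leq1.
\]
Let $\Delta_a$ be the Wasserstein-1 distance between the laws of $(w_a(+),w_a(-))$ under $\av\cdot$ and $\av\cdot'$. Each of $A_a(s)$, $\theta_a$ and $\rho_a$ differs from its primed version by at most $C\Delta_a$.

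\subsection*{One clause}
We claim that
\begin{equation}\label{eq:clause}
d\,\|\Delta_a\|_2\leq Ck^2D,\qquad \E\theta_a=0,\qquad d\,\E(\theta_a-\theta_a')^2\leq Ck^{-7}D^2.
\end{equation}
Change the surveys of the clause one at a time. By Lemma \ref{lem:influence},
\[
\Delta_a\leq C\sum_i\|P_i-P_i'\|\prod_{l\neq i}\big(\xi_0+\err(P_l)+\err(P_l')+e^{-ck}\big).
\]
By independence and regularity, $\|\Delta_a\|_2\leq Ck\xi_0^kD$. This gives the first claim. The second holds because reversing the sign of the literal of $o$ reverses $\theta_a$. For SAT the third claim follows from the first, since $d$ is exponential in $k$.

For XOR, let $g=e^{-yw_a(+)}-e^{-yw_a(-)}$. This is an odd function of $\prod_l\tanh(\beta h_l/2)$, and its first two derivatives are at most $(y/\beta)e^{2\beta}$ in absolute value. Fix $l\neq i$. Replacing a field with $|h_l|\geq H$ by $\pm\infty$ changes $\tanh(\beta h_l/2)$ by at most $2e^{-\beta H}$. So it changes $g$ by at most $e^{-ck}$, and $\partial g/\partial h_i$ by at most $e^{-ck}e^{-y|h_i|}$.

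As $g$ is odd in $h_l$, its average over $h_l\sim P_l$ is therefore bounded by $C\,\err(P_l)+e^{-ck}$. The same bound holds for the Lipschitz constant of this average in $h_i$. We have $\tanh(\theta_a/2)=\av g/(A_a(+)+A_a(-))$. Hence changing $P_i$ to $P_i'$ changes $\theta_a$ by at most
\[
C\,\|P_i-P_i'\|\big(\err(P_l)+\err(P_l')+e^{-ck}\big).
\]
Thus $\|\theta_a-\theta_a'\|_2\leq Ck^{-4}D$, which completes the proof of \eqref{eq:clause}.

Let an asterisk denote the values obtained when every survey is $P_*$. For XOR, $\theta_a^*=0$ and $\rho_a^*=1/\cosh(y/2)$. For SAT, $|\theta_a^*|\leq Cp$ and $\rho_a^*=1-p(1-e^{-y/2})^2+O(p^2)$. In both cases $d\,\E(\theta_a^*)^2\leq e^{-ck}$ and $d(1-\rho_a^*)\geq ck$. By \eqref{eq:near}, any two regular surveys have $D\leq Ck^{-5}$. Comparing with $P_*$ in \eqref{eq:clause}, and writing $\bar\rho_a=\max\{\rho_a,\rho_a'\}$, we obtain
\begin{equation}\label{eq:hard}
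d\,\E(1-\bar\rho_a)\geq ck,\qquad d\,\E\theta_a^2\leq Ck^{-17}.
\end{equation}
The constant $c$ in \eqref{eq:hard} does not depend on $c_0$.

\subsection*{The centre of the star}
Let $f$ be $1$-Lipschitz in our metric, with $|f|\leq C$, and let $X_0=\frac12(X_++X_-)$. We can write
\[
z\,f(h_o)=f(\infty)e^{-yX_+}+f(-\infty)e^{-yX_-}+e^{-yX_0}R_f(h_o).
\]
For $h\geq0$, the remainder is
\[
R_f(h)=e^{yh/2}\big[(1+e^{-\beta h})^{y/\beta}f(h)-f(\infty)\big]-f(-\infty)e^{-yh/2},
\]
and a symmetric formula holds for $h\leq0$. Since $y\leq\beta$, the bracket and its derivative are at most $Ce^{-yh}$ in absolute value. So $|R_f|,|R_f'|\leq C$.

Put $N=A(+)+A(-)$, $q=A(+)/N$ and $m_f=\av{e^{-yX_0}R_f(h_o)}/N$. Then
\[
P_o(f)=\frac{qf(\infty)+(1-q)f(-\infty)+m_f}{1+m_1},\qquad \log\frac q{1-q}=\sum_a\theta_a.
\]
The denominator equals $\av z/N\in[\frac12,1]$. We have $|m_f|\leq CA(0)/N\leq C\prod_a\rho_a$. Changing the surveys of one clause $a$ changes $\av{e^{-yX_0}R_f(h_o)}$ by at most $CA(0)\Delta_a$, and changes $\log N$ by at most $C\Delta_a$. Therefore
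\begin{equation}\label{eq:centre}
\|P_o-P_o'\|\leq C\Big|\sum_a(\theta_a-\theta_a')\Big|+C\Big(\prod_a\bar\rho_a\Big)\sum_a\Delta_a.
\end{equation}

\subsection*{Proof of (a)}
Since $A(s)\leq\av z\leq N$ for $s=\pm$, we have
\[
\frac{\av z\av z'}{(\av z'')^2}\leq\sum_{s,s'=\pm}\frac{A(s)A'(s')}{A''(s)A''(s')}.
\]
So, for either choice, $\Omega$ is bounded by a sum of at most four products $\prod_ag_a$. Here $0<g_a\leq C$, and $d\,\|g_a-1\|_2\leq1$ by \eqref{eq:clause}. As the number of clauses is Poisson,
\[
\E\Big[\Big(\sum_ax_a\Big)^2\prod_ag_a\Big]=e^{d\,\E(g_a-1)}\Big(d\,\E[x_a^2g_a]+\big(d\,\E[x_ag_a]\big)^2\Big).
\]
First take $x_a=\theta_a-\theta_a'$. It has mean zero, so $|d\,\E[x_ag_a]|=|d\,\E[x_a(g_a-1)]|\leq\|x_a\|_2$. By \eqref{eq:clause} the right-hand side is at most $Ck^{-7}D^2$. Next take $x_a=\Delta_a$, with $g_a\bar\rho_a^2$ in place of $g_a$. By \eqref{eq:clause} and \eqref{eq:hard} the right-hand side is at most $Ce^{-ck}k^4D^2$. Together with \eqref{eq:centre}, these two bounds prove (a).

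\subsection*{Proof of (b)}
We have $z\geq e^{-yX_+}=e^{-yX_0}e^{yh_o/2}$. Hence
\[
P_o(h\geq H)\geq\frac{A(+)-e^{yH/2}A(0)}{N}\geq q-e^{yH/2}\prod_a\rho_a,
\]
and similarly for the other sign. So
\[
\err(P_o)\leq\Big|\sum_a\theta_a\Big|+2e^{yH/2}\prod_a\rho_a.
\]
If $c_0$ is small enough, \eqref{eq:hard} shows that $P_o$ is regular, and that $\|\err(P_o)\|_2\leq e^{-ck}$ when all the inputs are $P_*$.

Thus $\cT$ preserves the compact set of regular laws. By (a), it contracts the Wasserstein-2 distance on this set by a factor $1/2$. The map $\cT$ and the functional \eqref{eq:B} are jointly continuous in $(\beta,y,\Pi)$, including at $\beta=\infty$. So these conclusions extend to $\beta=\infty$.

It follows that $\cT^j\Pi_*$ converges to the unique regular fixed point $\Pi_y$, and that $\Pi_y$ is within distance $e^{-ck}$ of $\Pi_*$. Uniqueness and compactness show that $\Pi_y$, and hence $\cB(y)$, is continuous in $(\beta,y)$.

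Finally, take $\beta<\infty$, and apply \eqref{eq:clause} with $P\sim\Pi_y$ and $P'=P_*$. Up to errors $e^{-ck}$,
\[
\E\log\av z=\E\log N=\log2+\frac d2\,\E\log\big(A_a^*(+)A_a^*(-)\big)=\log2+d\log M(y).
\]
The same comparison, for a clause with $k$ surveys, shows that the subtracted term in \eqref{eq:B} is within $e^{-ck}$ of $\alpha(k-1)\log M(y)$. So $|\cB(y)-\Phi(y)|\leq e^{-ck}$, and this extends to $\beta=\infty$ by continuity. \qed

\appendix

\section{Proofs of Lemmas \ref{lem:start} and \ref{lem:moments}}\label{app}

Throughout, we condition on the number $m$ of clauses. We may assume that $|m-\alpha n|\leq n^{2/3}$.

Consider two configurations at distance $\delta n$, and put $\delta'=\min\{\delta,1-\delta\}$. For a random clause, their violation indicators $V,V'$ have correlation coefficient
\[
\varrho=\frac{(1-\delta)^k-p}{1-p}\quad\text{(SAT)},\qquad \varrho=(1-2\delta)^k\quad\text{(XOR)}.
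\]
In both cases $\varrho\leq\bar\varrho:=(1-\delta')^k$. We have $\E e^{-t(V+V')}=(1-\varrho)M(t)^2+\varrho M(2t)$. Moreover, $M\geq1/2$ and $M(2t)-M(t)^2=p(1-p)(1-e^{-t})^2$. Let $S_t(\delta)$ be the sum of $e^{-tE(\sigma)-tE(\tau)}$ over the pairs at distance $\delta n$. It follows that
\begin{align}
n^{-1}\log\E S_t(\delta)&\leq2\Phi(t)+\ent(\delta)-\log2+4\lambda t^2\bar\varrho+o(1),\label{eq:far}\\
n^{-1}\log\E S_{y/2}(\delta)&\leq\Phi(y)+\ent(\delta)-c_1(1-\bar\varrho)+o(1),\label{eq:close}
\end{align}
where $c_1=\frac\lambda2(1-e^{-y_0/2})^2$.

\begin{proof}[Proof of Lemma \ref{lem:start}]
Use \eqref{eq:far} with $t=y_0$. We have $4\lambda y_0^2\leq\frac1{10}<\log2-\ent(\frac14)$, so
\[
\E Z_{y_0}^2\leq e^{(3/4)^kn+o(n)}(\E Z_{y_0})^2.
\]
By the Paley--Zygmund inequality, $Z_{y_0}\geq\frac12\E Z_{y_0}$ with probability at least $e^{-(3/4)^kn-o(n)}$.

Adding a random clause lowers $\log Z_{y_0}$ by an amount in $[0,y_0]$, and by Jensen's inequality this amount has mean at most $y_0p$. So the clause-exposure martingale of $\log Z_{y_0}$ has increments at most $y_0$, and total conditional variance at most $y_0^2pm\leq Cn$. By Freedman's inequality, for $x\leq1$ it deviates by $xn$ with probability at most $2e^{-cx^2n}$. Comparing the two probabilities gives $n^{-1}\E\log Z_{y_0}\geq\Phi(y_0)-e^{-ck}-o(1)$. The lemma follows from \eqref{eq:sandwich}.
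\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:moments}]
Choose a constant $\delta_1\in(0,\frac14)$ with $\ent(\delta_1)\leq c_1/4$. For $\delta_1\leq\delta'\leq\frac12-k^{-11}$, the right-hand side of \eqref{eq:far} with $t=y$ is at most
\[
2\Phi(y)-2k^{-22}+e^{-ck}+o(1)\leq2\Phi(y)-4\eta.
\]
For $r/2\leq\delta'\leq\delta_1$, we have $1-\bar\varrho\geq\frac12\min\{k\delta',1\}$ and $\ent(\delta)\leq\min\{C\delta'\log k,\ c_1/4\}$. So the right-hand side of \eqref{eq:close} is at most $\Phi(y)-ckr\leq\Phi(y)-5\eta$. Also $S_y(\delta)\leq Z_yS_{y/2}(\delta)$, and $Z_y\leq e^{n(\Phi(y)+\eta)}$ except with exponentially small probability. Markov's inequality now gives the bound for intermediate pairs.

For the bad configurations, symmetry gives
\[
\E\sum_{\sigma\ \mathrm{bad}}e^{-yE(\sigma)}=e^{n\Phi(y)+o(n)}\,\Pr{}^*[\sigma\text{ is bad}].
\]
On the right $\sigma$ is fixed, and under $\Pr^*$ the clauses are independent, with their signs tilted by $e^{-yV_a(\sigma)}/M(y)$. Their variables remain uniform. If $\sigma$ is bad, there are sets $T\subseteq S$ with $|T|=\lceil rn/100\rceil$, $|S|\leq11rn$ and $T\subseteq\Weak(S)$. Fix such sets, and let
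\[
\Xi_a=\sum_{v\in T}\ \min_\tau\big[V_a(\tau^{v\leftarrow-\sigma_v})-V_a(\tau^{v\leftarrow\sigma_v})\big],
\]
where $\tau$ ranges over the configurations equal to $\sigma$ outside $S$. Then $T\subseteq\Weak(S)$ implies $\sum_a\Xi_a<2H|T|$.

Suppose that exactly one position of $a$ lies in $S$, and that it lies in $T$. This has probability at least $k|T|/(2n)$. In this case $\Xi_a=1$ with probability $p/M(y)$, and $\Xi_a=-1$ with probability $pe^{-y}/M(y)$. So the conditional mean of $e^{-y\Xi_a/2}-1$ is $-p(1-e^{-y/2})^2/M(y)$.

Suppose instead that $j\geq2$ positions lie in $S$, at least one of them in $T$. This has probability at most $(k|T|/n)(11kr)^{j-1}$. In this case $\Xi_a\geq-j$. Moreover, $\Xi_a=0$ unless some assignment to these $j$ positions violates $a$, which has probability at most $2^{j+1}p$.

Altogether,
\[
\E^*e^{-y\Xi_a/2}\leq1-(c-Ckr)\,pk|T|/n.
\]
If $c_0$ is small enough, then $\Pr^*[T\subseteq\Weak(S)]\leq e^{yH|T|-ck|T|}\leq e^{-ckrn}$. There are at most $e^{Crn\log k}$ choices of $(S,T)$. Hence $\Pr^*[\sigma\text{ is bad}]\leq e^{-4\eta n}$, and Markov's inequality completes the proof.
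\end{proof}

\end{document}
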